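\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newcommand{\parname}{}
\newtheorem{innerpar}[thm]{\parname}
\newenvironment{para}[1]
  {\renewcommand{\parname}{#1}\begin{innerpar}}{\end{innerpar}}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\sd}{\operatorname{sd}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\FP}{\mathrm{FP}}

\title[Periodic modules over group rings]
{Periodic modules of finite type over group rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
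\keywords{Periodic module, contractible complex, cofibrant module,
Gorenstein projective module, periodic cohomology}
\subjclass[2020]{16E05, 16S34, 18G25, 20J05}

\begin{document}

\begin{abstract}
Let $G$ be an arbitrary group. We prove that a $\Q G$--module with a
periodic resolution by finitely generated projective modules is
projective, and that a $\Z G$--module with such a resolution is
cofibrant in the sense of Benson. This establishes the conjecture of
Dembegioti and Talelli for these modules, and shows that a group of
type $\FP_\infty$ with periodic rational cohomology has finite rational
cohomological dimension.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
A module $M$ is \emph{periodic} if there is an exact sequence
\[
0\longrightarrow M\longrightarrow L_{q-1}\longrightarrow\cdots
\longrightarrow L_0\longrightarrow M\longrightarrow 0
\]
with $q\geqslant1$ and all $L_i$ projective. It is \emph{periodic of
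finite type} if the $L_i$ can be taken finitely generated. Over a group
ring, the evident non-projective examples come from finite subgroups.
Two conjectures bear on whether there are others.

\medskip
\noindent
Dembegioti and Talelli \cite{DT} conjecture that every Gorenstein
projective $\Z G$--module is cofibrant, and prove this when $G$ lies in
Kropholler's class $\mathbf{LH}\mathfrak{F}$. A Gorenstein projective
module is a direct summand of a periodic Gorenstein projective module
\cite{BM}, so this is a conjecture about periodic modules.

\medskip
\noindent
Talelli \cite{Talelli} conjectures that a torsion-free group whose
cohomology is eventually periodic has finite cohomological dimension;
other coefficient rings are considered in \cite{Petrosyan}. Over $\Q$
the corresponding statement makes no reference to torsion, and it would
imply Burghelea's conjecture on cyclic homology \cite{Burghelea}. For
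groups of type $\FP_\infty$ in $\mathbf{LH}\mathfrak{F}$ it follows from
\cite{Kropholler,CK}, by which every $\Q G$--module of type
$\FP_\infty$ over such a group has finite projective dimension.

\medskip
\noindent
These results, like the recent ones in \cite{ET}, assume that the group
belongs to a hierarchically defined class. Here we settle the case of
finite type with no assumption on the group. \emph{For every group $G$,
periodic $\Q G$--modules of finite type are projective, and periodic
$\Z G$--modules of finite type are cofibrant and Gorenstein projective.
The latter are projective if $G$ is torsion-free and residually
finite.}

\medskip
\noindent
This falls short of the conjectures in their full generality. Our
method needs a finiteness hypothesis, and the statement just made is
false without one; see Example \eqref{exa:F}. Over $\Z$ we obtain
projectivity only for residually finite groups.

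\medskip
\noindent
The proof is geometric. It uses the principle that small volume forces
small dimension, which goes back to Gromov \cite{Gromov}; see
\cite{Guth,Papasoglu,Alpert}. As we understand it, a vanishing theorem
for high-dimensional cycles made of paths also underlies the proof of
the Bass trace conjecture in \cite{OpenAI}, and we claim no priority
for that geometric idea. The partitions we use are the exponentially
shifted Voronoi partitions of Miller, Peng and Xu \cite{MPX}, and we
repair them by the algorithm of Moser and Tardos \cite{MT}. All that we
need from this circle of ideas is proved below.

\medskip
\noindent
The main result is Theorem \eqref{thm:main}, a criterion for a complex
to be contractible. Section \ref{sec:main} reduces it to the existence
of certain chain maps. These are built in Section \ref{sec:existence},
using probabilistic estimates from Section \ref{sec:ties}. Section
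\ref{sec:summary} collects the consequences for modules and groups.

\section{Preliminaries}

\begin{para}{Setup}\label{setup}
We fix a group $G$ and a ring $R$. Modules are left modules. Unadorned
tensor products are over $\Z$ and carry the diagonal action. The letter
$S$ denotes a finite subset of $G$ with $1\in S=S^{-1}$, and we put
\[
s=\max\{2,|S|\},\qquad n=1000\,s^{16}.
\]
When $S$ generates $G$, we write $d$ for the left invariant word
metric. The ball of radius $r$ about $g$ is then $gS^r$, and it has at
most $s^r$ elements.
\end{para}

\begin{dfn}\label{dfn:supported}
A complex $X$ of free $RG$--modules is \emph{supported in $S$} if, for
some choice of bases, all matrix entries of all its differentials are
$R$--linear combinations of elements of $S$. The ranks may be infinite.
Equivalently, $X_i=\Z G\otimes V_i$ for free $R$--modules $V_i$ with
trivial action, and
\[
\partial(g\otimes v)=\sum_{a\in S}ga\otimes\partial_a v
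\]
for $R$--linear maps $\partial_a\colon V_i\to V_{i-1}$. The equation
$\partial^2=0$ then reads
\[
\tag{$*$}
\sum_{a,b\in S,\ ab=h}\partial_b\partial_a=0
\qquad\text{for every }h\in G.
\]
\end{dfn}

\begin{para}{Cofibrant modules}
Let $B(G)$ be the ring of functions $G\to\Z$ with finite image, with
the action $(gb)(x)=b(g^{-1}x)$. It is a free abelian group
\cite{Nobeling}. Following Benson \cite{Benson}, an $RG$--module $M$ is
\emph{cofibrant} if $B(G)\otimes M$ is projective over $RG$.

An acyclic complex $X$ of projective modules is \emph{totally acyclic}
if $\Hom_{RG}(X,L)$ is acyclic for every projective module $L$. The
cycle modules of such complexes are the \emph{Gorenstein projective}
modules.
\end{para}

\begin{para}{Paths}\label{paths}
Let $C$ be the standard resolution of $\Z$ over $\Z G$. Thus $C_j$ is
free abelian on the tuples $(g_0,\ldots,g_j)\in G^{j+1}$, and the
differential is the alternating sum of the deletions. A tuple is a
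\emph{$j$--path} if $g_{i-1}^{-1}g_i\in S$ for
$1\leqslant i\leqslant j$. We use two subcomplexes of $C$:
\begin{itemize}
\item $P$ consists of the terms $C_0,\ldots,C_{n-1}$. It has the
augmentation $\varepsilon\colon P\to\Z$.
\item $Y$ is spanned by the $n$--paths and their non-empty subtuples.
\end{itemize}
As $1\in S$, every $j$--path with $j\leqslant n$ belongs to $Y$. There
are only finitely many $G$--orbits of tuples in $Y$.
\end{para}

\begin{exa}\label{exa:F}
Thompson's group $F$ is of type $\FP_\infty$ and has
$\operatorname{H}^*(F,\Z F)=0$, by \cite{BG}. Resolve the trivial right
$\Q F$--module $\Q$ by finitely generated free modules, and let $X$ be
the $\Q F$--dual of the resolution. Then $X$ is acyclic, whereas
$\Hom_{\Q F}(X,\Q F)$ is not. The direct sum $M$ of all cycle modules
of $X$ is therefore a countably generated periodic module with
$\Ext^1_{\Q F}(M,\Q F)\neq0$. In particular, $M$ is not Gorenstein
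projective.
\end{exa}

\section{A condition for contractibility}\label{sec:main}

\noindent
We first state the main result. Its proof closes the section, and
relies on Proposition \eqref{prp:existence} from the next one.

\begin{thm}\label{thm:main}
Let $X$ be a complex of free $RG$--modules which is supported in $S$
and contractible as a complex of $R$--modules.
\begin{enumerate}
\item[(a)] There is an integer $m\geqslant1$, depending only on $G$ and
$S$, such that $m\cdot\id_X$ is null-homotopic over $RG$. In
particular, $X$ is contractible if $R$ is a $\Q$--algebra.
\item[(b)] The complex $B(G)\otimes X$ is contractible over $RG$, and
$X$ is totally acyclic.
\item[(c)] If $G$ is residually finite and the order of each torsion
element of $G$ is invertible in $R$, then $X$ is contractible over
$RG$.
\end{enumerate}
\end{thm}

\noindent
All three parts come from mapping the $n$--dimensional complex $Y$ into
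the $(n-1)$--dimensional complex $P$.

\begin{dfn}\label{dfn:compression}
Let $K$ be a subgroup of $G$, let $A$ be a $\Z K$--module, and let
$\alpha\in A$ be fixed by $K$. A \emph{$K$--compression with
coefficients $(A,\alpha)$} is a $K$--linear chain map
$f\colon Y\to A\otimes P$ such that $(1\otimes\varepsilon)f(g)=\alpha$
for every $g\in G$, regarded as an element of $Y_0$.
\end{dfn}

\begin{lem}\label{lem:factor}
Let $X$ be supported in $S$, and suppose that there is a
$K$--compression with coefficients $(A,\alpha)$. Then the map
\[
X\longrightarrow A\otimes X,\qquad x\longmapsto\alpha\otimes x,
\]
factors through $A\otimes P\otimes X$ as a chain map over $RK$. If $X$
is contractible over $R$, then this map is null-homotopic over $RK$.
\end{lem}

\begin{proof}
For $0\leqslant j\leqslant n$ define an $RG$--linear map
$\Delta_j\colon X_i\to Y_j\otimes X_{i-j}$ by
\[
\Delta_j(g\otimes v)=\sum_{a_1,\ldots,a_j\in S}(g_0,\ldots,g_j)\otimes
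\big(g_j\otimes\partial_{a_j}\cdots\partial_{a_1}v\big),
\]
where $g_0=g$ and $g_k=g_{k-1}a_k$. For $j<n$ consider the faces which
occur in $(\partial\otimes1)\Delta_{j+1}$. Deleting $g_0$ gives
$\Delta_j\partial$, and deleting $g_{j+1}$ gives
$(1\otimes\partial)\Delta_j$. After deleting $g_k$ with
$1\leqslant k\leqslant j$, the remaining group elements depend on $a_k$
and $a_{k+1}$ only through the product $a_ka_{k+1}$, so these terms add
up to zero by $(*)$. Hence
\[
(\partial\otimes1)\Delta_{j+1}+(-1)^j(1\otimes\partial)\Delta_j
=\Delta_j\partial\qquad(0\leqslant j<n).
\]
Let $f$ be the compression, and apply $f_j\otimes1$ to this equation.
Since $f_j\partial=\partial f_{j+1}$ and $f_n=0$, it follows that
\[
\sum_{j=0}^{n-1}(f_j\otimes1)\Delta_j\colon\
X\longrightarrow A\otimes P\otimes X
\]
is a chain map. Its composite with $1\otimes\varepsilon\otimes1$ sends
$x$ to $\alpha\otimes x$.

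Now let $X$ be contractible over $R$, and put $X'=A\otimes X$. Each
$P_j$ is free over $\Z K$. So $P_j\otimes X'$ is a direct sum of copies
of $\Z K\otimes X'\cong RK\otimes_RX'$, and this complex is
contractible over $RK$. The complex $A\otimes P\otimes X$ has a finite,
degreewise split filtration whose quotients are shifts of the
$P_j\otimes X'$. It is therefore contractible.
\end{proof}

\begin{para}{Chouinard's theorem}\label{chouinard}
For part (c) we need the extension of Chouinard's theorem
\cite{Chouinard} to crossed products, due to Aljadeff and Ginosar
\cite{AG}; see also \cite[sec.\,5]{Meir}. \emph{Let $N$ be a normal
subgroup of finite index in $G$. An $RG$--module is projective if it is
projective over $RK$ for every subgroup $K\supseteq N$ with $K/N$
elementary abelian.}
\end{para}

\begin{proof}[Proof of Theorem \eqref{thm:main}]
Let $G_0$ be the subgroup generated by $S$. The modules
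$\Z G_0\otimes V_i$ form a complex $X^0$ with
$X=RG\otimes_{RG_0}X^0$. Over $R$ it is a direct summand of $X$, and
hence contractible. Homotopies can be induced from $G_0$ to $G$, so in
(a) and (c) we may assume that $G=G_0$.

\medskip
\noindent
(a) Combine Proposition \eqref{prp:existence}(a) with Lemma
\eqref{lem:factor}.

\medskip
\noindent
(b) By Proposition \eqref{prp:existence}(b) and Lemma
\eqref{lem:factor}, the map $X^0\to B(G_0)\otimes X^0$ given by
$x\mapsto1\otimes x$ is null-homotopic. A choice of coset
representatives gives a $G_0$--equivariant map $G\to G_0$, and thus an
equivariant ring homomorphism from $B(G_0)$ to $B=B(G)$. So
$X^0\to B\otimes X^0$ is null-homotopic too. The identity of
$B\otimes X^0$ is the composite
\[
B\otimes X^0\longrightarrow B\otimes B\otimes X^0
\longrightarrow B\otimes X^0
\]
of $b\otimes x\mapsto b\otimes1\otimes x$ with multiplication. Hence
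$B\otimes X^0$ is contractible over $RG_0$, and the induced complex
$B\otimes X$ is contractible over $RG$.

Let $L$ be a projective $RG$--module. The constants form a direct
summand of the abelian group $B$, so evaluation at $1\in B$ is an
$RG$--linear surjection $\Hom_\Z(B,L)\to L$. It splits. Thus
$\Hom_{RG}(X,L)$ is a direct summand of the acyclic complex
\[
\Hom_{RG}(X,\Hom_\Z(B,L))\cong\Hom_{RG}(B\otimes X,L).
\]
As $X$ is acyclic, it is totally acyclic.

\medskip
\noindent
(c) There is a normal subgroup $N$ of finite index with the following
property: for each $g\in S^{6n}\setminus\{1\}$, the order of $gN$ is
neither $1$ nor a prime which is a non-unit in $R$. Indeed, for $g$ of
finite order it suffices that $g\notin N$. For $g$ of infinite order,
choose a finite quotient in which $g$ has order $k>1$, and then a finer
one in which $g^k$ is non-trivial. In that quotient, and in all finer
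finite ones, the order of $g$ is composite. Now intersect finitely many
subgroups.

Let $K/N$ be an elementary abelian $p$--subgroup of $G/N$. If $K=N$, or
if $p$ is a non-unit in $R$, then $K$ contains no conjugate of an
element of $S^{6n}\setminus\{1\}$. By Proposition
\eqref{prp:existence}(c) and Lemma \eqref{lem:factor}, the complex $X$
is contractible over $RK$, so its cycle modules are projective over
$RK$. If $p$ is a unit in $R$, their projectivity over $RK$ follows
from that over $RN$ by averaging. By \eqref{chouinard} the cycle
modules are projective over $RG$. As $X$ is acyclic, it is
contractible.
\end{proof}

\section{Existence of compressions}\label{sec:existence}

\noindent
In this section and the next, $S$ generates $G$. Our aim is the
following result.

\begin{prp}\label{prp:existence}
The following compressions exist:
\begin{enumerate}
\item[(a)] A $G$--compression with coefficients $(\Z,m)$, for some
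$m\geqslant1$.
\item[(b)] A $G$--compression with coefficients $(B(G),1)$.
\item[(c)] A $K$--compression with coefficients $(\Z,1)$, for each
subgroup $K$ which contains no conjugate of an element of
$S^{6n}\setminus\{1\}$.
\end{enumerate}
\end{prp}

\begin{para}{Winners}\label{winners}
For a tuple $\sigma$ let $|\sigma|$ be the convex hull of its entries
in the real vector space $\RR G$, which we equip with the
$\ell^1$--norm. For $y=\sum y_gg$ in such a hull and $c\in G$, put
$d(y,c)=\sum y_g\,d(g,c)$.

Let $\omega\colon G\to[0,n]$ be a function. An element $c\in G$ is a
\emph{winner at $y$} if it maximizes $\omega(c)-d(y,c)$. Suppose that
$y\in|\sigma|$ for an $n$--path $\sigma$ which starts at $g$. Then
$d(y,g)\leqslant n$ and $d(y,c)\geqslant d(g,c)-n$. So if $d(g,c)>3n$,
then
\[
\omega(c)-d(y,c)<-n\leqslant\omega(g)-d(y,g).
\]
Thus winners at $y$ exist, they lie in $gS^{3n}$, and they are
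determined by the restriction of $\omega$ to this ball.
\end{para}

\begin{dfn}\label{dfn:good}
A function $\omega\colon G\to[0,n]$ is \emph{good at $g$} if
\begin{enumerate}
\item it is injective on $gS^{3n}$, and
\item for each $n$--path $\sigma$ starting at $g$, there are at most
$n$ winners at each point of $|\sigma|$.
\end{enumerate}
It is \emph{good} if it is good at every $g$. The action
$(g\omega)(c)=\omega(g^{-1}c)$ preserves the set of good functions.
\end{dfn}

\noindent
The next statement is proved in Section \ref{sec:ties}.

\begin{prp}\label{prp:good}
There is a finite set $\Theta\subseteq[0,n]$ for which the set $\Omega$
of good functions $G\to\Theta$ has these properties:
\begin{enumerate}
\item[(a)] $\Omega$ carries a $G$--invariant Borel probability measure.
\item[(b)] $\Omega$ contains a $K$--invariant function for each $K$ as
in \eqref{prp:existence}(c).
\end{enumerate}
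\end{prp}

\begin{lem}\label{lem:fomega}
For $\omega\in\Omega$ there are chain maps of abelian groups
$f^\omega\colon Y\to P$ which preserve the augmentation and satisfy
$f^{g\omega}(g\sigma)=gf^\omega(\sigma)$. For a fixed tuple $\sigma$,
the chain $f^\omega(\sigma)$ depends on only finitely many values of
$\omega$.
\end{lem}

\begin{proof}
Let $\sigma$ be an $n$--path starting at $g$, and let $y\in|\sigma|$.
Every winner at a point of $|\sigma|$ close enough to $y$ is a winner
at $y$. By the Lebesgue number lemma and \eqref{dfn:good}(2), there is
an $\eta>0$ such that at most $n$ winners occur altogether on any
subset of $|\sigma|$ of diameter less than $\eta$. Up to translation
there are finitely many pairs $(\sigma,\omega|_{gS^{3n}})$, so one
$\eta$ serves for all of them.

Let $\sd$ be the barycentric subdivision operator on affine chains in
$\RR G$. It is a $G$--equivariant chain map which is the identity in
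degree zero. Choose $r$ such that, for every $n$--path $\sigma$, the
simplices of $\sd^r\sigma$ have diameter less than $\eta$.

For a point $y$ in the hull of an $n$--path, let $\ell_\omega(y)$ be
the winner at $y$ with the largest value of $\omega$. It is unique by
\eqref{dfn:good}(1). Applying $\ell_\omega$ to each vertex turns affine
simplices into tuples of group elements, and commutes with the
differentials.

For a tuple $\tau$ with entries in a set on which $\omega$ is
injective, define $\pi_\omega(\tau)$ as follows. It is zero if $\tau$
has a repeated entry. Otherwise it is $\tau$ sorted by increasing
$\omega$, multiplied by the sign of the sorting permutation. This is
the usual passage from ordered to oriented chains and back, so it
commutes with the differentials.

Put $f^\omega=\pi_\omega\ell_\omega\sd^r$. This is defined on $Y$,
because the winners which arise from one tuple of $Y$ lie in a single
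ball $gS^{3n}$. It is a chain map $Y\to C$. In degree $n$ every tuple
in $\ell_\omega\sd^r\sigma$ has $n+1$ entries, of which at most $n$ are
distinct. So $f^\omega$ vanishes in degree $n$ and takes values in $P$.
The remaining assertions are clear from the construction.
\end{proof}

\begin{proof}[Proof of Proposition \eqref{prp:existence}]
(a) Integrate $f^\omega$ against the measure in \eqref{prp:good}(a).
For each tuple the integrand is locally constant and has finitely many
values. The result is a $G$--compression with coefficients $(\RR,1)$.
Composing with a $\Q$--linear retraction $\RR\to\Q$ gives one with
coefficients $(\Q,1)$. Since $Y$ has finitely many orbits of tuples,
multiplication by some $m\geqslant1$ clears all denominators.

\medskip
\noindent
(b) Identify $B(G)\otimes P_j$ with the functions
$\varphi\colon G\to P_j$ of finite image, where
$(g\varphi)(x)=g\varphi(g^{-1}x)$. Fix $\omega\in\Omega$ and put
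$f(\sigma)(x)=f^{x\omega}(\sigma)$. This function of $x$ has finite
image, and
\[
f(g\sigma)(x)=f^{x\omega}(g\sigma)=gf^{g^{-1}x\omega}(\sigma)
=(gf(\sigma))(x).
\]
So $f$ is the required compression.

\medskip
\noindent
(c) Take $f^\omega$ for a $K$--invariant $\omega\in\Omega$.
\end{proof}

\section{How likely is a tie?}\label{sec:ties}

\noindent
It remains to prove Proposition \eqref{prp:good}. The first lemma below
says that a random function very rarely has $n+1$ simultaneous winners
on a given path. The second allows us to avoid all such ties at once.

Put $\gamma=4\log s$. Let $\mu$ be the probability measure on $\RR$
with density
\[
h(x)=\frac{\gamma e^{-\gamma x}}{1-e^{-\gamma n}}
\quad\text{for }0\leqslant x\leqslant n,
\qquad h(x)=0\quad\text{otherwise}.
\]

\begin{lem}\label{lem:tie}
Let $\sigma$ be an $n$--path, and let the values $\omega(c)$ be
independent with law $\mu$. The probability that some point of
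$|\sigma|$ has more than $n$ winners is at most
\[
e^2\big(e^2\gamma/\sqrt n\,\big)^n.
\]
\end{lem}

\begin{lem}\label{lem:LLL}
Let a group $\Gamma$ act on a countable set $V$, let $\Theta$ be a
finite probability space, and give $\Theta^V$ the product measure. For
each $v\in V$ let $N(v)\subseteq V$ be finite and non-empty, and let
$E_v\subseteq\Theta^V$ depend only on the coordinates in $N(v)$. Assume
that:
\begin{enumerate}
\item $N(gv)=gN(v)$ and $E_{gv}=gE_v$ for all $g\in\Gamma$;
\item each $E_v$ has probability at most $p$;
\item for each $v$ there are at most $D$ elements $w$ with
$N(v)\cap N(w)\neq\emptyset$.
\end{enumerate}
If $epD<1$, then there is a $\Gamma$--invariant Borel probability
measure on $\Theta^V$ for which every $E_v$ is a null set.
\end{lem}

\begin{proof}[Proof of Lemma \eqref{lem:tie}]
Write $\sigma=(g_0,\ldots,g_n)$ and $U=g_0S^{3n}$. The set
\[
T=\{t\in\RR^n\mid 1\geqslant t_1\geqslant\cdots\geqslant t_n\geqslant0\}
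\]
has volume $1/n!$, and $y(t)=g_0+\sum_it_i(g_i-g_{i-1})$ maps it onto
$|\sigma|$. For $c\in U$ the function
\[
\delta_c(t)=d(y(t),c)
=d(g_0,c)+\sum_{i=1}^nt_i\big(d(g_i,c)-d(g_{i-1},c)\big)
\]
is affine, and its partial derivatives lie in $[-1,1]$ because $\sigma$
is a path.

Let $I\subseteq U$ have $n+1$ elements. They are all winners at a
common point precisely when there is a pair $(t,u)\in T\times\RR$ with
\[
\omega(c)=u+\delta_c(t)\ \text{ for }c\in I,\qquad
\omega(c)\leqslant u+\delta_c(t)\ \text{ for }c\in U\setminus I.
\]
Parametrize this event by $t$, $u$ and the values $\omega(c)$ with
$c\in U\setminus I$. The parametrization is affine. Its determinant is
that of an $(n+1)\times(n+1)$ matrix with entries in $[-1,1]$, so by
Hadamard's inequality it has absolute value at most
$J=(n+1)^{(n+1)/2}$. Put $H(x)=\mu((x,\infty))$. By change of
variables, the event has probability at most
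\[
\tag{$\dagger$}
J\int_T\int_\RR\ \prod_{c\in I}h(u+\delta_c(t))
\prod_{c\in U\setminus I}\big(1-H(u+\delta_c(t))\big)\,du\,dt.
\]
This also holds if the determinant is zero, since the event is then
null.

Fix $t$, and set
\[
\lambda(u)=\sum_{c\in U}h(u+\delta_c(t)),\qquad
\Lambda(u)=\sum_{c\in U}H(u+\delta_c(t)).
\]
The function $\Lambda$ is absolutely continuous and non-negative, with
$\Lambda'=-\lambda$ almost everywhere. On $[0,n]$ we have
$h=\gamma(H+\kappa)$, where $\kappa=1/(s^{4n}-1)$, and so
$h\leqslant\gamma(H+\kappa)$ everywhere. As $|U|\leqslant s^{3n}$, we
have $\kappa|U|\leqslant1$, and therefore
\[
\lambda\leqslant\gamma(\Lambda+1).
\]
The second product in $(\dagger)$ is at most $e^{n+1-\Lambda(u)}$. The
sum of the first products over all $I$ is at most
$\lambda(u)^{n+1}/(n+1)!$. Hence the sum over $I$ of the inner
integrals is at most
\begin{align*}
\frac{e^{n+1}\gamma^n}{(n+1)!}\int_\RR(\Lambda+1)^ne^{-\Lambda}\lambda\,du
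&\leqslant
\frac{e^{n+1}\gamma^n}{(n+1)!}\int_0^\infty(x+1)^ne^{-x}\,dx\\
&\leqslant\frac{e^{n+2}\gamma^n}{n+1}.
\end{align*}
Integrating over $T$ bounds the probability in the lemma by
\[
\frac{(n+1)^{(n-1)/2}\,e^{n+2}\gamma^n}{n!}.
\]
Finally use $(n+1)^{n-1}\leqslant n^n$ and $n!\geqslant(n/e)^n$.
\end{proof}

\noindent
Lemma \eqref{lem:LLL} is an invariant form of the Lov\'asz local lemma;
see \cite{Bernshteyn} for results of this kind. We include the
argument, which is that of Moser and Tardos \cite{MT}.

\begin{proof}[Proof of Lemma \eqref{lem:LLL}]
Say that $v$ and $w$ \emph{overlap} if $N(v)\cap N(w)\neq\emptyset$.
Take independent random variables $\xi(c,k)\in\Theta$ and
$\zeta(v,t)\in[0,1]$, for $c,v\in V$, $k\geqslant0$ and $t\geqslant1$.
The former have the given law on $\Theta$, and the latter are uniform.

Start with $\omega(c)=\xi(c,0)$. In round $t$, \emph{select} $v$ if the
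current $\omega$ lies in $E_v$ and $\zeta(v,t)<\zeta(w,t)$ for all
$w\neq v$ overlapping $v$. Distinct elements selected in the same round
do not overlap. For each selected $v$ and each $c\in N(v)$, replace
$\omega(c)$ by the next unused sample $\xi(c,k)$.

To a selection of $v$ in round $t$ we attach a labelled rooted tree.
The root has label $v$. Go through the rounds $t-1,\ldots,1$ in this
order. Whenever an element $w$ selected in the round overlaps a label
already in the tree, add a node labelled $w$ as a child of a deepest
node whose label it overlaps. Each round adds finitely many nodes.

Two nodes with overlapping labels have different depths, and the deeper
one comes from the earlier round. Consider a node with label $w$, and
let $c\in N(w)$. All earlier replacements of $\omega(c)$ are recorded
in the tree. So the value of $\omega(c)$ at this selection of $w$ was
$\xi(c,k)$, where $k$ is the number of deeper nodes whose label $w'$
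has $c\in N(w')$. Thus the labelled tree determines which samples
witnessed $E_w$, and different nodes use disjoint sets of samples. A
given tree with $j$ nodes therefore occurs with probability at most
$p^j$.

The children of a node have distinct labels, each overlapping the label
of the parent. So the number of possible trees with root label $v$ and
$j$ nodes is at most the number of $j$--node subtrees containing the
root in the $D$--ary tree. That number is
$\frac1j\binom{Dj}{j-1}\leqslant(eD)^j$. Different selections of $v$
give trees with different numbers of nodes labelled $v$. Hence the
expected number of selections of $v$ is at most
$\sum_j(epD)^j<\infty$.

Each $c$ lies in at most $D$ of the sets $N(v)$, so almost surely every
coordinate of $\omega$ is eventually constant. Almost surely
$\zeta(v,t)$ is smaller than its finitely many competitors for
infinitely many $t$. If the limit function were in $E_v$, then $v$
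would thus be selected infinitely often. So the limit almost surely
avoids every $E_v$. The procedure is $\Gamma$--equivariant, and the law
of the limit is the required measure.
\end{proof}

\begin{proof}[Proof of Proposition \eqref{prp:good}]
By \eqref{winners}, goodness at $1$ depends only on the restriction to
$S^{3n}$. Let $Z\subseteq[0,n]^{S^{3n}}$ be the set where it fails.
This set is closed, since the hulls $|\sigma|$ are compact. At most
$s^n$ different $n$--paths start at $1$, and injectivity fails only on
a null set. By Lemma \eqref{lem:tie}, the product of copies of $\mu$
gives $Z$ measure at most
\[
\beta=s^ne^2\big(e^2\gamma/\sqrt n\,\big)^n.
\]
Round each coordinate down to a multiple of $1/k$. A point outside $Z$
stays outside $Z$ for all large $k$. By dominated convergence there is
a $k$ for which the rounded function lies in $Z$ with probability at
most $p=2\beta$. Let $\Theta$ be the set of multiples of $1/k$ in
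$[0,n]$, with the law of the rounded variable.

Put $D=s^{6n}$. Since $\gamma\leqslant2s$ and $\sqrt n>31s^8$, we have
\[
epD=2e^3\big(e^2\gamma s^7/\sqrt n\,\big)^n<2e^3\,2^{-n}<1.
\]

\medskip
\noindent
(a) Apply Lemma \eqref{lem:LLL} with $\Gamma=V=G$ and $N(g)=gS^{3n}$,
where $E_g$ is the event of not being good at $g$.

\medskip
\noindent
(b) The projection $G\to K\backslash G$ is injective on each ball
$gS^{3n}$. Indeed, if $c$ and $xc$ lie in the ball and $x\in K$, then
$c^{-1}xc\in S^{6n}$, so $x=1$. Apply Lemma \eqref{lem:LLL} with
$\Gamma$ trivial and $V=K\backslash G$. Here $N(Kg)$ is the image of
$gS^{3n}$, and $E_{Kg}$ is the event that the pullback to $G$ is not
good at $g$. By injectivity this event has probability at most $p$. The
set $N(Kg)$ meets $N(Kg')$ only if $g'\in KgS^{6n}$, so the same $D$
applies. A function avoiding all the $E_{Kg}$ pulls back to a
$K$--invariant element of $\Omega$.
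\end{proof}

\section{Summary}\label{sec:summary}

\noindent
We now list the consequences of Theorem \eqref{thm:main}. The group $G$
is again arbitrary.

\medskip
\noindent
(1) \emph{Let $M$ be a periodic $RG$--module of finite type which is
projective over $R$. Then $M$ is cofibrant and Gorenstein projective.
It is projective if $R$ is a $\Q$--algebra. It is also projective if
$G$ is residually finite and the orders of its torsion elements are
invertible in $R$.}

\smallskip
Splice copies of the periodic sequence into an acyclic complex $L$ of
finitely generated projective modules. It is contractible over $R$.
Choose modules $L_i'$, periodically in $i$, with $L_i\oplus L_i'$
finitely generated and free. Let $E$ be the direct sum of the
contractible complexes $L_i'\xrightarrow{=}L_i'$ placed in degrees
$i+1$ and $i$. Then $X=L\oplus\Sigma L\oplus E$ is a periodic complex
of finitely generated free modules. With periodic bases it involves
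finitely many matrices, so it is supported in some finite set $S$.

Theorem \eqref{thm:main} applies to $X$, and $M$ is a direct summand of
one of its cycle modules. Since $B(G)$ is free abelian, $B(G)\otimes M$
is a direct summand of a cycle module of $B(G)\otimes X$, which is a
contractible complex of free modules. All the assertions follow.

Projectivity over $R$ is automatic when $R$ has finite left global
dimension, because $M$ is an arbitrarily high syzygy. The cases $R=\Q$
and $R=\Z$ give the statement in the Introduction. In particular, the
conjecture of Dembegioti and Talelli holds over every group for
periodic modules of finite type.

\medskip
\noindent
(2) \emph{Let $k$ be a field of characteristic zero. If a $kG$--module
$M$ has a free resolution supported in $S$, then
$\pd_{kG}M<1000\,s^{16}$.}

\smallskip
The resolution $X$ is induced from a resolution over the subgroup
generated by $S$, so we may assume that $S$ generates $G$. By
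\eqref{prp:existence}(a) and \eqref{lem:factor}, the identity of $X$
factors through $P\otimes X$. Hence, in the derived category, the
identity of $M$ factors through $P\otimes M$. This is a complex of free
$kG$--modules in degrees $0,\ldots,n-1$, so $\Ext^n_{kG}(M,-)=0$.

\medskip
\noindent
(3) \emph{Let $G$ be of type $\FP_\infty$ over $\Q$. Suppose that the
functors $\operatorname{H}^i(G,-)$ and $\operatorname{H}^{i+q}(G,-)$ on
$\Q G$--modules are naturally isomorphic for some $i,q\geqslant1$. Then
$\cd_\Q G<\infty$.}

\smallskip
In a resolution of $\Q$ by finitely generated projective modules, let
$M$ and $M'$ be the syzygies of orders $i-1$ and $i+q-1$. Then
$\Ext^1(M,-)\cong\Ext^1(M',-)$. By the Hilton--Rees theorem \cite{HR},
the modules $M$ and $M'$ are isomorphic modulo maps which factor
through projectives. As both are finitely generated, there are finitely
generated projective modules $L$ and $L'$ with
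$M\oplus L\cong M'\oplus L'$. Add $L'$ to the first two terms, and $L$
to the last two terms, of the exact sequence leading from $M'$ to $M$.
This shows that $M\oplus L$ is periodic of finite type. By (1), the
module $M$ is projective.

\medskip
\noindent
(4) \emph{Let $G$ be of type $\FP_\infty$ over $\Q$ with
$\cd_\Q G<\infty$, and let $z$ be a central element of infinite order.
Then $\cd_\Q G/\langle z\rangle<\infty$.}

\smallskip
The quotient $\bar G=G/\langle z\rangle$ is of type $\FP_\infty$ over
$\Q$, because $G$ and $\langle z\rangle$ are \cite[prop.\,2.7]{Bieri}.
The Gysin sequence gives
$\operatorname{H}^i(\bar G,-)\cong\operatorname{H}^{i+2}(\bar G,-)$ for
$i>\cd_\Q G$, so (3) applies.

Burghelea's conjecture \cite{Burghelea} concerns an element $z$ of
infinite order, with centralizer $Z(z)$, in a group with a finite
classifying space. It asserts that the groups
$\operatorname{H}_{*+2i}(Z(z)/\langle z\rangle,\Q)$ have inverse limit
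zero under the Gysin maps. By (4), this holds whenever $Z(z)$ is of
type $\FP_\infty$ over $\Q$.

\medskip
\noindent
The measure in \eqref{prp:good}(a) is real valued, and our argument
does not control the primes dividing the integer $m$ in Theorem
\eqref{thm:main}(a). This leaves the following.

\begin{para}{Question}
Does Theorem \eqref{thm:main}(c) hold without residual finiteness?
\end{para}

\end{document}
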